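\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks = true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bk}{\Bbbk}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\scO}{\mathscr{O}}
\newcommand{\scL}{\mathscr{L}}
\newcommand{\scT}{\mathscr{T}}
\newcommand{\scE}{\mathscr{E}}
\newcommand{\scF}{\mathscr{F}}
\newcommand{\scS}{\mathscr{S}}
\newcommand{\scV}{\mathscr{V}}
\newcommand{\scH}{\mathscr{H}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfQ}{\mathsf{Q}}
\newcommand{\sfN}{\mathsf{N}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\coH}{\mathsf{H}}
\newcommand{\Db}{D^{\mathrm{b}}}
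\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Av}{\mathsf{Av}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Tilting bundles on flag varieties]{Tilting bundles on flag varieties and Springer resolutions over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every generalized flag variety $\bG/\bP$, of any type, carries an equivariant tilting vector bundle defined over $\Z$, whose higher self-extensions also vanish after any nef twist. It follows that every twisted flag variety over any field is derived equivalent to a finite-dimensional algebra, has a Be{\u\i}linson-type resolution of the diagonal of minimal length, and satisfies Orlov's conjecture on the dimension of derived categories. The same method provides an integral form of the noncommutative Springer resolution.
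\end{abstract}

\maketitle

\section{Introduction}

\subsection{From central sheaves to tilting bundles}

In~\cite{brr}, Bezrukavnikov, Riche and Rider began the description of the affine Hecke category with coefficients of positive characteristic in terms of equivariant coherent sheaves for the dual group $\bG$. This description was completed in~\cite{br} under a bound on the characteristic, and has since been obtained over $\Z$ by Dhillon--Taylor~\cite{dt1,dt2}. A key step in~\cite{brr}, modelled on~\cite{ab}, is that the central sheaf attached to a tilting $\bG$-module becomes tilting in the Iwahori--Whittaker category~\cite[Theorem~8.1]{brr}. Taylor~\cite{taylor} has removed the restrictions on the coefficients in this theorem. On the coherent side, it says that the highest weight structure on equivariant sheaves on the Springer resolution is compatible with tensoring by $\bG$-modules that have a good filtration.

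The present paper draws consequences of this kind of compatibility for \emph{non-equivariant} sheaves. Forgetting the equivariance amounts to tensoring with $\scO(\bG)$, and $\scO(\bG)$ has a good filtration. So equivariant tilting objects have no higher extensions even as ordinary sheaves. On the Springer resolution this gives a tilting bundle over $\Z$. Our main point is that the principle also applies on the flag variety, and on all partial flag varieties, where it answers an old question.

\subsection{Tilting bundles on flag varieties}
\label{ss:intro-flag}

A vector bundle $\scT$ on a quasi-compact separated scheme is called \emph{tilting} if $\Ext^i(\scT,\scT)=0$ for $i>0$ and if $R\Hom(\scT,-)$ kills no nonzero object of the quasi-coherent derived category. This functor is then an equivalence with the derived category of right $\End(\scT)$-modules.

Be{\u\i}linson~\cite{beilinson} and Kapranov~\cite{kapranov} found tilting bundles, in characteristic $0$, on projective spaces, flag varieties of type $\mathbf{A}$ and quadrics. Since then every $\bG/\bP$ has been expected to carry one. The conjecture is usually stated in a stronger form, which asks in characteristic $0$ for a full strong exceptional collection of equivariant vector bundles. Many cases have been treated individually; see~\cite{kp,svdk} for references. Characteristic-free tilting bundles on Grassmannians were constructed by Buchweitz--Leuschke--Van den Bergh~\cite{blv} and Efimov~\cite{efimov}. The best general result known to us is due to Samokhin and van der Kallen~\cite{svdk}, who construct full exceptional collections on all $\bG/\bP$ over $\Z$. Their objects are a priori complexes, and their theorem does not give the vanishing of higher extensions between them.

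Let $\bG$ be a split, semisimple, simply connected group scheme over $\Z$, and let $\bP \subset \bG$ be a standard parabolic subgroup. A subscript $R$ indicates base change to a commutative ring $R$.

\begin{thm}
\label{thm:main}
There exists a $\bG$-equivariant vector bundle $\scT$ on $\bG/\bP$ such that, for every commutative ring $R$:
\begin{enumerate}
\item
$\scT_R$ is a tilting bundle on $(\bG/\bP)_R$;
\item
$\Ext^i(\scT_R,\scT_R \otimes \scL_R)=0$ for all $i>0$ and all globally generated line bundles $\scL$ on $\bG/\bP$.
\end{enumerate}
For such $\scL$ the $\Z$-module $\Hom(\scT,\scT \otimes \scL)$ is free of finite rank, its formation commutes with base change, and over any field it has a good filtration.
\end{thm}

By a \emph{twisted flag variety} over a field $\K$ we mean the variety of parabolic subgroups of a given Galois-stable type in a semisimple $\K$-group. The \emph{Rouquier dimension} of a triangulated category is the least $n$ such that all objects can be built from a single object using finite sums, shifts, direct summands and at most $n$ cones~\cite{rouquier}.

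\begin{cor}
\label{cor:main}
Let $X$ be a twisted flag variety of dimension $d$ over an arbitrary field. Then $X$ carries a tilting bundle $\scT$, and the following hold.
\begin{enumerate}
\item
\label{it:gldim}
The finite-dimensional algebra $A=\End(\scT)$ has global dimension $d$, and $\Db\Coh(X) \cong \Db(\mathrm{mod}\text{-}A)$.
\item
\label{it:diagonal}
The structure sheaf of the diagonal in $X \times X$ has a resolution
\[
0 \to \scS_d \to \cdots \to \scS_0 \to \scO_{\mathrm{diag}} \to 0
\]
in which each $\scS_i$ is a direct summand of a finite sum of copies of $\scT \boxtimes \scT^\vee$.
\item
\label{it:orlov}
The Rouquier dimension of $\Db\Coh(X)$ is $d$.
\end{enumerate}
For $X=\bG/\bP$, a resolution as in~\eqref{it:diagonal} exists over $\Z$.
\end{cor}

Statement~\eqref{it:orlov} is the case of flag varieties of a conjecture made by Orlov~\cite{orlov} for all smooth quasi-projective varieties. To our knowledge Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are new, for general $\bG/\bP$, already over $\mathbb{C}$.

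\begin{rmk}
Over an algebraically closed field, the indecomposable summands of the bundle in Theorem~\ref{thm:main} do not depend on the choices made, see~\S\ref{ss:canonical}. We do not prove that they are exceptional. The stronger conjecture recalled above is therefore not settled here.
\end{rmk}

\subsection{The noncommutative Springer resolution}

Let $\bT \subset \bB \subset \bG$ be the split maximal torus and the standard Borel subgroup. Consider the multiplicative Grothendieck--Springer scheme $\tG=\bG \times^{\bB} \bB$, with its smooth morphism to $\bT$. The fiber over $1$ is the Springer resolution of the unipotent variety.

\begin{thm}
\label{thm:springer}
There exists a $\bG$-equivariant tilting bundle on $\tG$. For any commutative ring $R$ and any point of $\bT(R)$, its pullback to $\tG \times_{\bT} \mathrm{Spec}(R)$ is a tilting bundle. In particular, the multiplicative Springer resolution carries a tilting bundle over $\Z$ and over every field.
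\end{thm}

Bezrukavnikov and Mirkovi\'c~\cite{bm} constructed a tilting bundle on the Lie algebra version of $\tG$ over $\Z[1/h!]$, where $h$ is the Coxeter number, using localization in characteristic $>h$. The role of equivariant tilting objects in that setting has been studied by Dodd~\cite{dodd} and Mautner--Riche~\cite{mr}. What is new in Theorem~\ref{thm:springer} is that no prime is inverted. It is a short deduction from~\cite{dt1,taylor}. These two papers are not used for the results of~\S\ref{ss:intro-flag}.

\subsection{Strategy of proof}

The proof of Theorem~\ref{thm:main} is short because it rests on two deep theorems about $\bB$-modules, due to van der Kallen and Mathieu (Theorem~\ref{thm:vdk-mathieu} below). This theory, initiated by Joseph and Polo~\cite{polo}, is also the basis of~\cite{svdk}. It provides ``standard'' and ``costandard'' $\bB$-modules. Instead of passing from these to exceptional objects, we glue them into tilting objects in the sense of Ringel~\cite{ringel}. More precisely, we construct complexes of $\bP$-modules $T_\lambda$, and we prove that:
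\begin{enumerate}
\item
the associated complexes on $\bG/\bP$ have no higher extensions, even after a nef twist;
\item
they are vector bundles;
\item
those with $|\lambda| \leq |\rho|$ generate the derived category.
\end{enumerate}
In the first step, Mathieu's theorem plays the role that~\cite[Theorem~8.1]{brr} plays for the Springer resolution.

\subsection{Contents}

Section~\ref{sec:prelim} contains notation and a criterion for recognizing tilting bundles. Section~\ref{sec:gluing} gives the gluing construction. In Section~\ref{sec:P-modules} we recall the theory of $\bB$-modules and extend what we need of it to $\bP$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, Corollary~\ref{cor:main} in Section~\ref{sec:diagonal}, and Theorem~\ref{thm:springer} in Section~\ref{sec:springer}.

\section{Preliminaries on tilting bundles}
\label{sec:prelim}

In this section we fix notation and prove three general lemmas, which will be applied both to $\bG/\bP$ and to $\tG$.

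\subsection{Notation}

We take the roots of $\bB$ to be negative. We write $\bX$ for the character lattice of $\bT$, $\bX^+$ for the set of dominant weights, $\Sigma$ for the set of simple roots, $\varpi_\alpha$ ($\alpha \in \Sigma$) for the fundamental weights, and $\rho$ for their sum. The Weyl group is denoted $W$, and its longest element $w_0$. We fix a $W$-invariant Euclidean scalar product on $\mathbb{R} \otimes \bX$, with norm $|\cdot|$. A subset $I \subset \Sigma$ determines subgroups $W_I \subset W$ and $\bP_I \supset \bB$.

If $\bH$ is $\bG$ or one of the groups $\bP_I$, we denote by $\Rep(\bH)$ the category of $\bH$-modules which are finitely generated over $\Z$. A \emph{lattice} is such a module which is free over $\Z$. Every object of $\Db\Rep(\bH)$ is represented by a bounded complex of lattices~\cite{serre}, so it has a derived dual $M^\vee$. We say that $\mu$ is a \emph{weight} of a complex if it is a weight of its cohomology. The rank-one $\bB$-lattice of weight $\lambda$ is denoted $\Z_\lambda$. For $\eta \in \bX^+$ we set $\sfN(\eta)=\Ind_{\bB}^{\bG}(\Z_\eta)$. A complex $M$ of $\bP$-modules defines a $\bG$-equivariant perfect complex $\scL(M)$ on $\bG/\bP$, and we write $\scL(\lambda)$ for $\scL(\Z_\lambda)$.

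Given a family of objects in a triangulated category, angle brackets $\langle \cdots \rangle$ denote the strictly full triangulated subcategory it generates. When we also allow direct summands we speak of the \emph{thick} subcategory it generates.

\subsection{Forgetting the equivariance}

Let $Y$ be a separated scheme of finite type over $\Z$ with an action of $\bG$. We write $\Hom_{Y/\bG}$ for morphisms between equivariant perfect complexes, and $\Hom_Y$ for morphisms between the underlying complexes.

\begin{lem}
\label{lem:forget}
Let $\scE,\scE'$ be equivariant perfect complexes on $Y$. Assume that $\Hom_{Y/\bG}(\scE,\scE' \otimes \sfN(\eta)[i])=0$ for all $i>0$ and $\eta \in \bX^+$. Then $\Hom_Y(\scE,\scE'[i])=0$ for all $i>0$.
\end{lem}

\begin{proof}
The object $M=R\Hom_Y(\scE,\scE')$ is a bounded complex of $\bG$-modules. The assumption says that $\coH^i(\bG,M \otimes \sfN(\eta))=0$ for $i>0$. The regular representation $\scO(\bG)$ is an increasing union of lattices which are iterated extensions of modules $\sfN(\eta)$, see~\cite[\S II.4.20 and Chap.~II.B]{jantzen}. Since cohomology commutes with such unions, for $i>0$ we obtain
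\[
\coH^i(M)=\coH^i(\bG,M \otimes \scO(\bG))=0. \qedhere
\]
\end{proof}

\subsection{A criterion}

\begin{lem}
\label{lem:criterion}
Let $Y$ be projective over a noetherian affine scheme, and let $\scL$ be an ample, globally generated line bundle on $Y$. Let $(\scE_j : j \in J)$ be a family of perfect complexes. Assume that:
\begin{enumerate}
\item
for $i>0$, $n \geq 0$ and $j,j' \in J$, the groups
\[
\Hom_Y(\scE_j,\scE_{j'}[i]), \quad \Hom_Y(\scE_j,\scL^{n}[i]), \quad \Hom_Y(\scL^{-n},\scE_j[i])
\]
vanish;
\item
the thick subcategory generated by the $\scE_j$ contains all powers of $\scL$.
\end{enumerate}
Then each $\scE_j$ is a vector bundle placed in degree $0$, and $\bigoplus_{j \in J_0} \scE_j$ is a tilting bundle for every sufficiently large finite subset $J_0 \subset J$.
\end{lem}

\begin{proof}
Let $m$ be the largest degree in which $\scE_j$ has a nonzero cohomology sheaf. By Serre's theorems, for $n \gg 0$ we have
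\[
\coH^m(Y,\scE_j \otimes \scL^n)=\coH^0(Y,\scH^m(\scE_j) \otimes \scL^n) \neq 0.
\]
Hence $m \leq 0$. The same argument applies to $\scE_j^\vee$. So all derived fibers of $\scE_j$ lie both in degrees $\leq 0$ and in degrees $\geq 0$, which proves the first claim.

Choose $r+1$ sections generating $\scL$. The twists of their Koszul complex show that $\langle \scO_Y,\scL,\dots,\scL^r \rangle$ contains all powers of $\scL$. These $r+1$ line bundles lie in the thick subcategory generated by finitely many of the $\scE_j$. Since $\scL$ is ample, a quasi-coherent complex $\scF$ with $R\Hom(\scL^n,\scF)=0$ for all $n \in \Z$ is zero. The second claim follows.
\end{proof}

\subsection{Base change}

\begin{lem}
\label{lem:base-change}
Let $Y$ be separated, flat and of finite type over a noetherian ring $R_0$, and let $R$ be a commutative $R_0$-algebra.
\begin{enumerate}
\item
If $\scV$ is a vector bundle on $Y$ without higher cohomology, then $\scV_R$ has no higher cohomology. Moreover $\coH^0(Y,\scV)$ is flat over $R_0$, and its formation commutes with base change.
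\item
If $\scT$ is a tilting bundle on $Y$, then $\scT_R$ is a tilting bundle on $Y_R$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $R\Gamma(Y_R,\scV_R) \cong \coH^0(Y,\scV) \otimes^L_{R_0} R$. The left-hand side lies in degrees $\geq 0$ and the right-hand side in degrees $\leq 0$. As $R$ is arbitrary, this proves the first statement.

For the second one, we apply the first to $\scV=\scT^\vee \otimes \scT$. The morphism $q : Y_R \to Y$ is affine, so $q_*$ kills no nonzero object. We conclude using the isomorphism $R\Hom(\scT_R,-) \cong R\Hom(\scT,q_*(-))$.
\end{proof}

\section{Gluing standard and costandard objects}
\label{sec:gluing}

In this section we give a triangulated version of Ringel's construction~\cite{ringel}. The argument is the one used for gluing weight structures~\cite{bondarko}. It does not require a base field.

\subsection{Statement}
\label{ss:gluing-statement}

Let $\sfD$ be a triangulated category, and let $(\Lambda,\preceq)$ be a partially ordered set in which every element has finitely many predecessors. An \emph{ideal} in $\Lambda$ is a subset which contains the predecessors of all its elements. Assume we are given morphisms $f_\lambda : \Delta_\lambda \to \nabla_\lambda$ in $\sfD$, for $\lambda \in \Lambda$, such that:
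\begin{enumerate}
\item[(a)]
$\Hom(\Delta_\lambda,\nabla_\mu[i])=0$ for all $\lambda,\mu \in \Lambda$ and $i>0$;
\item[(b)]
the cone of $f_\lambda$ belongs to $\langle \nabla_\mu : \mu \prec \lambda \rangle$.
\end{enumerate}
Let $\sfD^\Delta$ be the closure under extensions of the objects $\Delta_\lambda[n]$ with $n \leq 0$, together with $0$. Let $\sfD^\nabla$ be the closure under extensions of the objects $\nabla_\lambda[n]$ with $n \geq 0$, together with $0$. By~(a) we have $\Hom(M,M'[i])=0$ for $M \in \sfD^\Delta$, $M' \in \sfD^\nabla$ and $i>0$.

\begin{prop}
\label{prop:gluing}
There exist objects $T_\lambda \in \sfD^\Delta \cap \sfD^\nabla$ \textup{(}$\lambda \in \Lambda$\textup{)} such that for every ideal $\Omega \subset \Lambda$ we have
\[
\langle T_\lambda : \lambda \in \Omega \rangle = \langle \nabla_\lambda : \lambda \in \Omega \rangle.
\]
\end{prop}

\subsection{Proof of Proposition~\ref{prop:gluing}}

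We construct by induction objects $T_\lambda \in \sfD^\Delta \cap \sfD^\nabla$ and morphisms $T_\lambda \to \nabla_\lambda$ with cone in $\langle \nabla_\mu : \mu \prec \lambda \rangle$. The assertion about ideals follows from this by a second induction.

Assume that the $T_\mu$ with $\mu \prec \lambda$ have been constructed, and let $\sfA$ be the class of their finite direct sums. Then $\langle \sfA \rangle=\langle \nabla_\mu : \mu \prec \lambda \rangle$. For classes of objects $\mathsf{X}$ and $\mathsf{Y}$, let $\mathsf{X} * \mathsf{Y}$ be the class of objects $E$ that fit in a distinguished triangle $X \to E \to Y \to X[1]$ with $X \in \mathsf{X}$ and $Y \in \mathsf{Y}$. This operation is associative.

There are no nonzero morphisms from $\sfA$ to $\sfA[i]$ for $i>0$. So if $n \geq m$, every triangle defining an object of $\sfA[n] * \sfA[m]$ splits. Hence $\sfA[n] * \sfA[m] \subset \sfA[m] * \sfA[n]$ for $n \geq m$, and $\sfA[n] * \sfA[n] = \sfA[n]$. It follows that every object of $\langle \sfA \rangle$ lies in $\sfA[-r] * \cdots * \sfA[r]$ for some $r \geq 1$.

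Complete $f_\lambda$ to a distinguished triangle $K \to \Delta_\lambda \to \nabla_\lambda \to K[1]$. By~(b) we have $K \in \langle \sfA \rangle$. So there is a distinguished triangle $K' \to K \to K'' \to K'[1]$ with
\[
K' \in \sfA[-r] * \cdots * \sfA[-1], \qquad K'' \in \sfA * \cdots * \sfA[r].
\]
In particular $K'[1] \in \sfD^\Delta$ and $K'' \in \sfD^\nabla$. Let $T_\lambda$ be the cone of the composition $K' \to K \to \Delta_\lambda$. By the octahedral axiom we have distinguished triangles
\[
\Delta_\lambda \to T_\lambda \to K'[1] \xrightarrow{[1]}, \qquad K'' \to T_\lambda \to \nabla_\lambda \xrightarrow{[1]}.
\]
The first one shows that $T_\lambda \in \sfD^\Delta$. The second one shows that $T_\lambda \in \sfD^\nabla$, and provides the required morphism. \qed

\section{Modules for Borel and parabolic subgroups}
\label{sec:P-modules}

In this section we check that the assumptions of~\S\ref{ss:gluing-statement} can be met in $\Db\Rep(\bP)$.

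\subsection{Sections on Schubert varieties}
\label{ss:Schubert}

For $w \in W$ let $X_w \subset \bG/\bB$ be the Schubert scheme, and let $\partial X_w$ be the union of the $X_y$ with $y<w$. Given $\lambda \in \bX$, write $\lambda=w\lambda^+$ with $\lambda^+$ dominant and $w$ of minimal length. We denote the length of $w$ by $\delta(\lambda)$, and set
\[
\sfP(\lambda)=\coH^0(X_w,\scL(\lambda^+)), \qquad \sfQ(\lambda)=\ker \bigl( \sfP(\lambda) \to \coH^0(\partial X_w,\scL(\lambda^+)) \bigr).
\]
These are the \emph{dual Joseph module} and the \emph{minimal relative Schubert module} attached to $\lambda$. They are $\bB$-lattices, and their formation commutes with base change~\cite[Chap.~7]{vdk-book}.

We write $\mu \prec \lambda$ if either $|\mu|<|\lambda|$, or $|\mu|=|\lambda|$ and $\delta(\mu)<\delta(\lambda)$. This defines a partial order on $\bX$ in which every element has finitely many predecessors. For $I \subset \Sigma$, we denote by $\lambda_I$ the unique element of $W_I\lambda$ which pairs nonpositively with the coroots of all roots in $I$.

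We will use the following standard facts; see~\cite[Chap.~II.13--II.14]{jantzen} and~\cite[Chap.~2]{vdk-book}.
\begin{enumerate}
\item[(S1)]
The $\lambda$-weight spaces of $\sfP(\lambda)$ and $\sfQ(\lambda)$ are $\bB$-submodules of rank $1$. All other weights $\mu$ of $\sfP(\lambda)$ satisfy $\mu \prec \lambda$. All other weights $\mu$ of $\sfQ(\lambda)$ satisfy $|\mu|<|\lambda|$. For $\eta \in \bX^+$ we have $\sfP(\eta)=\Z_\eta$ and $\sfP(w_0\eta)=\sfN(\eta)$.
\item[(S2)]
The complex $R\Ind_{\bB}^{\bP_I}\sfP(\lambda)$ is concentrated in degree $0$, and is isomorphic to $\sfP(\lambda_I)$ as a $\bB$-module. The evaluation map $\sfP(\lambda_I) \to \sfP(\lambda)$ is surjective.
\item[(S3)]
The weights of $R\Ind_{\bB}^{\bP_I}(\Z_\mu)$ lie in the convex hull of $W_I\mu$. If $\mu$ pairs nonnegatively with the coroots of the roots in $I$, this complex is a lattice in which each weight in $W_I\mu$ has multiplicity $1$.
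\end{enumerate}
(The first claim in~(S3) is clear when $I$ has one element. The general case follows by composing inductions along a reduced expression of the longest element of $W_I$.) By~(S2) with $\lambda=0$ and the tensor identity, we have $R\Ind_{\bB}^{\bP_I}(M) \cong M$ for any $M$ in $\Db\Rep(\bP_I)$.

\subsection{Cohomology vanishing}

Over a field $\bk$, an \emph{excellent filtration} of a finite-dimensional $\bB_\bk$-module is a filtration with subquotients of the form $\sfP(\lambda)_\bk$. In the following statement, the first part is due to van der Kallen~\cite{vdk}, see also~\cite[\S 3.2]{vdk-book}. The second part is due to Mathieu~\cite{mathieu}, see also~\cite[Chap.~6]{vdk-book}. (Our dominant weights are called antidominant in~\cite{vdk-book}.)

\begin{thm}[van der Kallen, Mathieu]
\label{thm:vdk-mathieu}
Let $\bk$ be an algebraically closed field.
\begin{enumerate}
\item
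\label{it:vdk}
For $\lambda,\mu \in \bX$ and $i>0$ we have $\coH^i(\bB_\bk,\sfQ(\mu)_\bk \otimes \sfP(\lambda)_\bk)=0$.
\item
\label{it:mathieu}
If $M$ has an excellent filtration and $\nu \in \bX^+$, then $M \otimes \bk_\nu$ has an excellent filtration.
\end{enumerate}
\end{thm}

We need the following well-known consequence.

\begin{cor}
\label{cor:vanishing}
For $\lambda,\mu \in \bX$, $\nu,\eta \in \bX^+$ and $i>0$ we have
\[
\coH^i \bigl( \bB, \sfQ(\mu) \otimes \sfP(\lambda) \otimes \Z_\nu \otimes \sfN(\eta) \bigr)=0.
\]
\end{cor}

\begin{proof}
We first work over an algebraically closed field $\bk$, which we omit from the notation. Let us show by induction on $\delta(\lambda)$ that $\sfP(\lambda) \otimes \sfN(\eta)$ has an excellent filtration. If $\lambda$ is dominant this module is $\bk_\lambda \otimes \sfP(w_0\eta)$, and Theorem~\ref{thm:vdk-mathieu}\eqref{it:mathieu} applies. Otherwise, choose $\alpha \in \Sigma$ with $\langle \lambda,\alpha^\vee \rangle<0$. Then $\delta(s_\alpha\lambda)<\delta(\lambda)$. By~(S2) and the tensor identity we have
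\[
\sfP(\lambda) \otimes \sfN(\eta) \cong R\Ind_{\bB}^{\bP_{\{\alpha\}}} \bigl( \sfP(s_\alpha\lambda) \otimes \sfN(\eta) \bigr).
\]
By~(S2) again, this induction functor preserves the existence of an excellent filtration, which completes the induction. Both parts of Theorem~\ref{thm:vdk-mathieu} now give the desired vanishing over $\bk$.

For a $\bB$-lattice $M$, the groups $\coH^i(\bB,M)$ are computed by the $\bT$-invariants in the Hochschild complex of the unipotent radical $\bU$. The terms $(M \otimes \scO(\bU)^{\otimes n})^{\bT}$ of this complex are free of finite rank. So $\coH^i(\bB,M)$ is finitely generated, and $\coH^i(\bB,M) \otimes \bk$ embeds in $\coH^i(\bB_\bk,M_\bk)$ for every field $\bk$. The vanishing over $\Z$ follows.
\end{proof}

\subsection{Standard and costandard objects for \texorpdfstring{$\bP$}{P}}
\label{ss:standard}

From now on we write $\bP=\bP_I$, and set
\[
\Lambda=\{\lambda \in \bX \mid \lambda=\lambda_I\},
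\]
with the order induced by $\preceq$. For $\lambda \in \Lambda$ we define objects of $\Db\Rep(\bP)$ by
\[
\nabla_\lambda = R\Ind_{\bB}^{\bP} \sfP(\lambda), \qquad \Delta_\lambda = \bigl( R\Ind_{\bB}^{\bP} \sfQ(-\lambda) \bigr)^\vee.
\]
By~(S2), $\nabla_\lambda$ is a lattice whose restriction to $\bB$ is $\sfP(\lambda)$. Note that $\Delta_0=\nabla_0=\Z$. For $M$ in $\Db\Rep(\bP)$, the tensor identity and Frobenius reciprocity give
\begin{equation}
\label{eqn:adjunction}
\Hom_{\bP}(\Delta_\lambda,M[i]) \cong \Hom_{\bB}(\sfQ(-\lambda)^\vee,M[i]) \cong \coH^i(\bB,\sfQ(-\lambda) \otimes M).
\end{equation}
By~(S1) we have morphisms of $\bB$-modules $\sfQ(-\lambda)^\vee \twoheadrightarrow \Z_\lambda \hookrightarrow \sfP(\lambda)$. We denote by $f_\lambda : \Delta_\lambda \to \nabla_\lambda$ the morphism which corresponds to their composition under~\eqref{eqn:adjunction}.

\begin{lem}
\label{lem:weights}
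Let $\Omega \subset \Lambda$ be an ideal, and let $M$ be in $\Db\Rep(\bP)$. If $\mu_I \in \Omega$ for every weight $\mu$ of $M$, then $M$ belongs to $\langle \nabla_\lambda : \lambda \in \Omega \rangle$.
\end{lem}

\begin{proof}
Set $\widetilde{\Omega}=\{\mu \in \bX \mid \mu_I \in \Omega\}$. Let $\mu \in \widetilde{\Omega}$, and let $\mu'$ be a weight of $\sfP(\mu)$. By~(S2), $\mu'$ is a weight of the $\bP$-module $\sfP(\mu_I)$, hence so is $\mu'_I$. By~(S1) we deduce that $\mu'_I \preceq \mu_I$, so that $\mu' \in \widetilde{\Omega}$. Using~(S1) and induction along $\preceq$, we obtain that in $\Db\Rep(\bB)$ we have
\[
\langle \Z_\mu : \mu \in \widetilde{\Omega} \rangle = \langle \sfP(\mu) : \mu \in \widetilde{\Omega} \rangle.
\]

The restriction of $M$ to $\bB$ belongs to the left-hand side. Indeed, its cohomology modules have finite filtrations with subquotients $C \otimes \Z_\mu$, where $\mu \in \widetilde{\Omega}$ and $C$ is a finitely generated abelian group. Now apply $R\Ind_{\bB}^{\bP}$. This functor sends $M$ to $M$, and $\sfP(\mu)$ to $\nabla_{\mu_I}$.
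\end{proof}

\begin{lem}
\label{lem:cone}
For $\lambda \in \Lambda$, the cone of $f_\lambda$ belongs to $\langle \nabla_\mu : \mu \in \Lambda, \ \mu \prec \lambda \rangle$.
\end{lem}

\begin{proof}
The module $\sfQ(-\lambda)$ contains $\Z_{-\lambda}$, and the weights of the quotient have norm $<|\lambda|$. Since $-\lambda$ pairs nonnegatively with the coroots of the roots in $I$, (S3) shows the following. The $\mu$-weight space of $\Delta_\lambda$ is $\Z$, placed in degree $0$, if $\mu \in W_I\lambda$. All other weights of $\Delta_\lambda$ have norm $<|\lambda|$.

The morphism $\sfQ(-\lambda)^\vee \to \sfP(\lambda)$ factors through $f_\lambda$, and it is an isomorphism on $\lambda$-weight spaces. So $f_\lambda$ is a surjection $\Z \to \Z$, hence an isomorphism, on $\lambda$-weight spaces. As $f_\lambda$ is $\bP$-equivariant, the same holds for all weights in $W_I\lambda$.

Let now $\mu$ be a weight of the cone. By what precedes, either $|\mu|<|\lambda|$, or $\mu$ is a weight of $\nabla_\lambda$ outside $W_I\lambda$. In the second case $\mu_I$ is a weight of $\sfP(\lambda)$ different from $\lambda$. In both cases $\mu_I \prec \lambda$, and Lemma~\ref{lem:weights} applies.
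\end{proof}

\subsection{Generation}

We set
\[
\Omega_0=\{\lambda \in \Lambda \mid |\lambda| \leq |\rho|\}.
\]
This is a finite ideal in $\Lambda$. The next lemma is a variant of the argument behind Steinberg's basis~\cite{steinberg}; a finer statement is proved in~\cite{svdk}.

\begin{lem}
\label{lem:generation}
The triangulated category $\Db\Rep(\bP)$ is generated by the objects $\nabla_\lambda \otimes V$, where $\lambda \in \Omega_0$ and $V$ is a $\bG$-lattice.
\end{lem}

\begin{proof}
Let $\mathsf{C} \subset \Db\Rep(\bB)$ be the triangulated subcategory generated by the objects $\Z_\mu \otimes V$, where $|\mu| \leq |\rho|$ and $V$ is a $\bG$-lattice. It is stable under tensoring by $\bG$-lattices. We show by induction on $|\lambda|$ that it contains each $\Z_\lambda$.

Let $\lambda=w\lambda^+$ with $|\lambda|>|\rho|$. Fundamental weights have nonnegative scalar products, so $\lambda^+$ is not a sum of distinct fundamental weights. Hence there is $\alpha \in \Sigma$ with $\langle \lambda^+,\alpha^\vee \rangle \geq 2$. Set $\xi=\lambda^+-\varpi_\alpha$. Then $\xi$ is dominant, $(\xi,\alpha)>0$, and $|\xi|<|\lambda|$. By induction, $M=\Z_{w\xi} \otimes \sfN(\varpi_\alpha)$ belongs to $\mathsf{C}$.

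The weights of $M$ are the $w(\xi+\gamma)$, where $\gamma$ runs over the weights of $\sfN(\varpi_\alpha)$. The weight $\gamma=\varpi_\alpha$ contributes $\lambda$, with multiplicity $1$. For any other $\gamma$ we have $|\gamma| \leq |\varpi_\alpha|$, and $\varpi_\alpha-\gamma$ is a sum of simple roots in which $\alpha$ occurs. So $(\xi,\gamma)<(\xi,\varpi_\alpha)$, and $|\xi+\gamma|<|\lambda|$. Thus $M$ has a filtration with one subquotient $\Z_\lambda$ and all other subquotients in $\mathsf{C}$. It follows that $\Z_\lambda \in \mathsf{C}$.

We conclude that $\mathsf{C}=\Db\Rep(\bB)$. Applying $R\Ind_{\bB}^{\bP}$, we see that $\Db\Rep(\bP)$ is generated by the objects $R\Ind_{\bB}^{\bP}(\Z_\mu) \otimes V$ with $|\mu| \leq |\rho|$. By~(S3) and Lemma~\ref{lem:weights}, each $R\Ind_{\bB}^{\bP}(\Z_\mu)$ with $|\mu| \leq |\rho|$ belongs to $\langle \nabla_\lambda : \lambda \in \Omega_0 \rangle$.
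\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

\subsection{Construction of the bundle}
\label{ss:construction}

We apply Section~\ref{sec:gluing} to $\sfD=\Db\Rep(\bP)$ and to the morphisms $f_\lambda$ of~\S\ref{ss:standard}. Condition~(a) follows from~\eqref{eqn:adjunction} and Corollary~\ref{cor:vanishing} with $\nu=\eta=0$. Condition~(b) is Lemma~\ref{lem:cone}. Proposition~\ref{prop:gluing} therefore provides objects $T_\lambda \in \sfD^\Delta \cap \sfD^\nabla$, and we set
\[
\scT = \bigoplus_{\lambda \in \Omega_0} \scL(T_\lambda).
\]

The globally generated line bundles on $\bG/\bP$ are the $\scL(\nu)$, where $\nu$ is a dominant character of $\bP$. Fix such a $\nu$. By~\eqref{eqn:adjunction} and Corollary~\ref{cor:vanishing}, for $M \in \sfD^\Delta$, $M' \in \sfD^\nabla$ and $\eta \in \bX^+$ we have
\begin{equation}
\label{eqn:equivariant-vanishing}
\Hom_{\bP}(M,M' \otimes \Z_\nu \otimes \sfN(\eta)[i])=0 \quad \text{for $i>0$.}
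\end{equation}
The functor $\scL(-)$ identifies this group with the corresponding group of equivariant morphisms on $\bG/\bP$. So Lemma~\ref{lem:forget} gives
\begin{equation}
\label{eqn:vanishing}
\Hom_{\bG/\bP}(\scL(M),\scL(M') \otimes \scL(\nu)[i])=0 \quad \text{for $i>0$.}
\end{equation}

Let us check the assumptions of Lemma~\ref{lem:criterion} for the family $(\scL(T_\lambda) : \lambda \in \Omega_0)$ and any ample line bundle on $\bG/\bP$. The first assumption follows from~\eqref{eqn:vanishing}, since the trivial module $\Z=\Delta_0=\nabla_0$ belongs to $\sfD^\Delta \cap \sfD^\nabla$. For the second one, note that if $V$ is a $\bG$-lattice then $\scL(M \otimes V)$ is, non-equivariantly, a direct sum of copies of $\scL(M)$. By Lemma~\ref{lem:generation} and Proposition~\ref{prop:gluing}, the triangulated category generated by the $\scL(T_\lambda)$ with $\lambda \in \Omega_0$ thus contains $\scL(M)$ for every $M$. In particular it contains all line bundles.

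We conclude that $\scT$ is a $\bG$-equivariant vector bundle, and that it is tilting.

\subsection{End of the proof}

By~\eqref{eqn:vanishing}, the vector bundle $\scT^\vee \otimes \scT \otimes \scL(\nu)$ has no higher cohomology. Lemma~\ref{lem:base-change} then implies statements~(1) and~(2) of the theorem. It also shows that the finitely generated $\Z$-module $H=\Hom(\scT,\scT \otimes \scL(\nu))$ is free, and that its formation commutes with base change.

By~\eqref{eqn:equivariant-vanishing} we have $\coH^i(\bG,H \otimes \sfN(\eta))=0$ for all $i>0$ and $\eta \in \bX^+$. By the universal coefficient theorem the same holds over any field $\bk$. So $H_\bk$ has a good filtration, by~\cite[Proposition~II.4.16]{jantzen}. \qed

\subsection{Complement: independence of the choices}
\label{ss:canonical}

The arguments of~\S\ref{ss:construction} show more. For any $M \in \sfD^\Delta \cap \sfD^\nabla$, the complex $\scT \oplus \scL(M)$ is again a tilting bundle, and it satisfies statement~(2) of Theorem~\ref{thm:main}.

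Let $\bk$ be an algebraically closed field. The indecomposable summands of any tilting bundle on $(\bG/\bP)_\bk$ form a basis of the Grothendieck group, since they correspond to the indecomposable projective modules over an algebra of finite global dimension. So there are $|W/W_I|$ of them, up to isomorphism. It follows that every indecomposable summand of $\scL(M)_\bk$ is a summand of $\scT_\bk$. In particular, the set of summands of $\scT_\bk$ does not depend on the choices made in Proposition~\ref{prop:gluing}.

\begin{rmk}
Take $\bP=\bB$. If $\lambda^+$ is minuscule then $\Delta_\mu=\Z_\mu$ for all $\mu \in W\lambda$, so that $\sfP(\lambda) \in \sfD^\Delta \cap \sfD^\nabla$. We also have $\Delta_\rho=\nabla_\rho=\Z_\rho$. For $\mathrm{SL}_3$ this accounts for all six summands: the line bundles $\scO$, $\scL(\varpi_1)$, $\scL(\varpi_2)$, $\scL(\rho)$, and the pullbacks of the rank-$2$ tautological quotient bundles on the two projective planes.
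\end{rmk}

\section{Twisted forms and the diagonal}
\label{sec:diagonal}

In this section we prove Corollary~\ref{cor:main}. We denote the relative canonical bundle of a smooth scheme $X$ by $\omega_X$.

\subsection{Descent}

\begin{prop}
\label{prop:twisted}
Any twisted flag variety $X$ over a field $\K$ carries a tilting bundle $\scT$ such that $\Ext^i(\scT,\scT \otimes \omega_X^{-1})=0$ for $i>0$.
\end{prop}

\begin{proof}
Choose $\bG$ and $\bP=\bP_I$ such that $X$ becomes isomorphic to $\bG/\bP$ over $\overline{\K}$. Let $\Gamma$ be the finite group of pinned automorphisms of $\bG$ which stabilize $I$, and set $\bH=\bG_{\mathrm{ad}} \rtimes \Gamma$. Then $X$ is the twist of $(\bG/\bP)_\K$ by an $\bH_\K$-torsor.

Let $\scT_0$ be the bundle constructed in~\S\ref{ss:construction}. Decompose it as $\bigoplus_\chi \scT_0^\chi$ according to the characters of the center of $\bG$. For each $\chi$, choose a nonzero $\bG$-lattice $V_\chi$ on which the center acts through $\chi^{-1}$. Then $\scT_1=\bigoplus_\chi \scT_0^\chi \otimes V_\chi$ is $\bG_{\mathrm{ad}}$-equivariant, and $\scT_2=\bigoplus_{\gamma \in \Gamma} \gamma^*\scT_1$ is $\bH$-equivariant.

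The group $\Gamma$ permutes the objects $\Delta_\lambda$, and also the objects $\nabla_\lambda$, so it preserves $\sfD^\Delta \cap \sfD^\nabla$. Hence, non-equivariantly, $\scT_2$ is a direct summand of $\scL(M)$ for some $M \in \sfD^\Delta \cap \sfD^\nabla$. It also contains $\scT_0$ as a direct summand. Since $\omega_{\bG/\bP}^{-1}$ is globally generated, \S\ref{ss:canonical} shows that $(\scT_2)_{\overline{\K}}$ has the properties in the statement.

By equivariance, $(\scT_2)_\K$ descends to a vector bundle $\scT$ on $X$. The functor $R\Hom(\scT,-)$ commutes with the faithfully flat extension $\K \subset \overline{\K}$, so $\scT$ inherits these properties.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:main}}

We follow the method of Ballard--Favero~\cite{bf}. Let $X$ be a twisted flag variety over a field, with $\scT$ as in Proposition~\ref{prop:twisted}. We also allow $X=\bG/\bP$ over $\Z$, with $\scT$ as in Theorem~\ref{thm:main}. Let $d$ be the relative dimension of $X$, and set $A=\End(\scT)$.

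The dual of a tilting bundle on $X$ is tilting, because duality preserves perfect complexes. By the K\"unneth formula and~\cite[\S 3.4]{bvdb}, the bundle $\scS=\scT \boxtimes \scT^\vee$ is then tilting on $X \times X$. Its endomorphism algebra $E$ is the enveloping algebra of $A$. Under the equivalence $R\Hom(\scS,-)$, the sheaf $\scO_{\mathrm{diag}}$ corresponds to $R\Gamma(X,\scT^\vee \otimes \scT)$, that is, to the $E$-module $A$ placed in degree $0$. Since $X$ is smooth, $\scO_{\mathrm{diag}}$ is perfect. So this module has finite projective dimension, say $n$. As $E$ is noetherian, we have $\Ext^n_E(A,E) \neq 0$.

On the other hand, duality for the diagonal embedding gives
\[
\Ext^i_E(A,E) \cong \Ext^i_{X \times X}(\scO_{\mathrm{diag}},\scS) \cong \coH^{i-d}(X,\scT \otimes \scT^\vee \otimes \omega_X^{-1}).
\]
The right-hand side vanishes unless $i=d$, so $n=d$. Transporting a projective resolution of length $d$ back to $X \times X$, we obtain the resolution in~\eqref{it:diagonal}.

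Assume now that the base is a field. The global dimension of $A$ is at most its projective dimension as a bimodule, which is $d$. The skyscraper sheaf $\scO_x$ at a closed point corresponds to an $A$-module, and $\Ext^d(\scO_x,\scO_x) \neq 0$. So the global dimension is exactly $d$. The equivalence $R\Hom(\scT,-)$ restricts to perfect complexes, and this proves~\eqref{it:gldim}.

Finally, let $\scF$ be in $\Db\Coh(X)$. The integral transform of $\scF$ with kernel $\scS_i$ is a direct summand of a finite sum of shifts of $\scT$. By~\eqref{it:diagonal}, $\scF$ is obtained from these $d+1$ objects by $d$ cones. So the Rouquier dimension is at most $d$. It is at least $d$ by~\cite[Theorem~7.17]{rouquier}, which proves~\eqref{it:orlov}. \qed

\section{The Springer resolution}
\label{sec:springer}

In this section we prove Theorem~\ref{thm:springer}. The tilting objects now come from the affine Hecke category, and Mathieu's theorem is replaced by the tilting property of central sheaves.

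\subsection{Reminder on the constructible side}

Let $\mathcal{H}$ be the universal monodromic affine Hecke category of the complex group dual to $\bG$, with coefficients in $\Z$ and convolution product $\star$; see~\cite{dt1} and~\cite[\S 2]{dt2}. For $w$ in the extended affine Weyl group it contains standard, costandard and tilting objects $\Delta^{\mathcal{H}}_w$, $\nabla^{\mathcal{H}}_w$ and $\Xi_w$. We set $\Xi=\Xi_{w_0}$. For $\lambda \in \bX$ we denote by $\mathsf{t}(\lambda)$ the corresponding translation, and by $\scO_{\tG}(\lambda)$ the pullback of $\scL(\lambda)$ to $\tG$. A $\bG$-lattice is called \emph{tilting} if it has a good filtration and a Weyl filtration.

We will use the following facts. The first three are from~\cite{dt1}, see also~\cite[\S\S 2--3]{dt2}. The fourth is due to Taylor~\cite{taylor}, and extends the tilting theorems of~\cite{ab,brr}.
\begin{enumerate}
\item[(H1)]
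The objects $\Xi_w$ are compact generators of $\mathcal{H}$, and each has a finite standard filtration and a finite costandard filtration. We have $\Hom(\Delta^{\mathcal{H}}_x,\nabla^{\mathcal{H}}_y[i])=0$ for $i>0$. The object $\Delta^{\mathcal{H}}_x$ is inverse to $\nabla^{\mathcal{H}}_{x^{-1}}$, and $\Delta^{\mathcal{H}}_x \star \Delta^{\mathcal{H}}_y$ is an iterated extension of objects $\Delta^{\mathcal{H}}_z[n]$ with $n \leq 0$.
\item[(H2)]
The Whittaker averaging functor $\Av : \mathcal{H} \to \mathcal{H}_\chi$ is a morphism of left $\mathcal{H}$-modules. It preserves compact objects, its image generates $\mathcal{H}_\chi$, and $\Hom(\Av(M),\Av(M')) \cong \Hom(M \star \Xi,M')$.
\item[(H3)]
There is a monoidal functor $F$ from equivariant perfect complexes on $\tG$ to $\mathcal{H}$, such that $\Av \circ F$ is an equivalence onto the compact objects of $\mathcal{H}_\chi$. For dominant $\lambda$ it sends $\scO_{\tG}(\lambda)$ to $\nabla^{\mathcal{H}}_{\mathsf{t}(\lambda)}$. For a $\bG$-lattice $V$ it sends $V \otimes \scO_{\tG}$ to the central sheaf $\sZ(V)$, which commutes with all objects of $\mathcal{H}$.
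\item[(H4)]
If $V$ is a tilting lattice, then $\sZ(V) \star \Xi$ is tilting. In particular it has a finite standard filtration.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:springer}}

Let $\scE_w$ be the equivariant perfect complex on $\tG$ which corresponds to $\Av(\Xi_w)$ under the equivalence in~(H3).

Let $\scE$ be either one of the $\scE_x$, or $\scO_{\tG}(-\lambda)$ with $\lambda$ dominant. It corresponds to $\Av(M)$, where $M$ is $\Xi_x$ or $\Delta^{\mathcal{H}}_{\mathsf{t}(-\lambda)}$. In both cases $M$ has a standard filtration. Similarly, let $\scE'$ be either one of the $\scE_y$, or $\scO_{\tG}(\lambda')$ with $\lambda'$ dominant. It corresponds to $\Av(M')$, where $M'$ has a costandard filtration.

For a tilting lattice $V$, (H2) and~(H3) give
\begin{align*}
\Hom_{\tG/\bG}(\scE,\scE' \otimes V[i]) &\cong \Hom_{\mathcal{H}}(\sZ(V^\vee) \star M \star \Xi,M'[i]) \\
&\cong \Hom_{\mathcal{H}}(M \star \sZ(V^\vee) \star \Xi,M'[i]).
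\end{align*}
By~(H4) and~(H1), the object $M \star \sZ(V^\vee) \star \Xi$ is an iterated extension of objects $\Delta^{\mathcal{H}}_z[n]$ with $n \leq 0$. So this group vanishes for $i>0$.

Each $\sfN(\eta)$ is the quotient of a tilting lattice by a sublattice which has a good filtration and strictly smaller weights, see~\cite[\S\S II.E.19--E.20]{jantzen}. By induction on $\eta$, the same vanishing therefore holds for $V=\sfN(\eta)$. Lemma~\ref{lem:forget} now shows that
\[
\Hom_{\tG}(\scE,\scE'[i])=0 \quad \text{for $i>0$.}
\]

The scheme $\tG$ is projective over $\bG$, and $\scO_{\tG}(\rho)$ is ample and globally generated. We have just checked the first assumption of Lemma~\ref{lem:criterion} for this line bundle and the family $(\scE_w)$. The second assumption holds because, by~(H1)--(H3), the thick subcategory generated by the $\scE_w$ contains all equivariant perfect complexes. Hence the $\scE_w$ are vector bundles, and a finite direct sum of them is tilting. The remaining assertions follow from Lemma~\ref{lem:base-change}, applied with $R_0=\scO(\bT)$. \qed

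\end{document}
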